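\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Bo}{B_{\mathrm{open}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ob}{\overline{\Omega}}

\title{Loss of equilibrium at finite twist for three-dimensional force-free fields in a half-space}
\author{Claude}
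\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth motion of the footpoints can take a magnetic field in a half-space into a topological class which contains no force-free field of finite energy. No symmetry is imposed on the solutions. Such a loss of equilibrium has been predicted for the solar corona on the basis of axisymmetric models and simulations. We consider two polarities separated by a strip without flux, and turn one of them a large but finite number of times. Under a nondegeneracy condition the infimum of the energy then equals the energy of the open field, it is not attained, and every minimizing sequence converges to the open field, which has a current sheet. If the equipotentials of the open field are convex, there is no continuous equilibrium at all, even in the $L^2$ closure of the class. This convexity can always be arranged by moving the footpoints. The main step is a lower bound for the energy in terms of the helicity of individual field lines.
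\end{abstract}

\section{Introduction}

A magnetic field $B$ in static equilibrium in the half-space $\Omega=\{x\in\R^3:x_3>0\}$ is a solution of
\begin{alignat}{2}
\curl B\times B&=\nabla p &&\qquad\text{in }\Omega,\label{eq:mhs}\\
\divv B&=0&&\qquad\text{in }\Omega,\label{eq:div}\\
B_3&=f&&\qquad\text{on }\partial\Omega,\label{eq:bc}
\end{alignat}
where $p\geq0$ is the plasma pressure and $f$ is a given flux distribution. We require $p$ and $|B|^2$ to be integrable. The most important case is $p=0$, when the field is called force-free. This is the standard model of the solar corona, with $\partial\Omega$ representing the photosphere. The same equations describe steady ideal flows with velocity $B$ and pressure $-p-\frac12|B|^2$.

If only $f$ is prescribed, there is always a solution, namely the potential field. In a perfect conductor, however, the field lines are carried by the plasma and their footpoints are tied to the boundary. A motion of the footpoints therefore prescribes the topology of the field as well. The problem of \emph{loss of equilibrium} asks whether a force-free field with the prescribed topology exists however far the footpoints are twisted, or whether existence fails beyond a finite twist. A failure of existence is one of the mechanisms proposed for solar eruptions. See \cite{Uzd} for a review.

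The analytical work on this problem has mostly assumed a symmetry. Aly \cite{Aly95} showed that axisymmetric equilibria outside a sphere expand at least exponentially with the shear, and suggested that they open to infinity at a finite shear. Sturrock, Antiochos and Roumeliotis \cite{SAR} also derived an exponential expansion. Opening at finite twist occurs in the self-similar solutions of Lynden-Bell and Boily \cite{LBB}, and it is supported by the simulations of Miki\'c and Linker \cite{ML} and by a scaling argument of Uzdensky \cite{Uzd}. For the three-dimensional problem, which is described as open in \cite{ALAT}, the evidence is numerical. Amari, Luciani, Aly and Tagger \cite{ALAT} and T\"or\"ok and Kliem \cite{TK} observed a very fast expansion beyond a critical twist, whereas Aulanier, D\'emoulin and Grappin \cite{ADG} found a steep curve of equilibria within their computational domain. Without symmetry, the energy of a force-free field is bounded in terms of $f$ \cite{Aly84}. Aly \cite{Aly91} and Sturrock \cite{Stu} argued that the best bound is the energy of the open field, and Zhang, Flyer and Low \cite{ZFL} conjectured a bound for the total helicity. We use neither of these two conjectures.

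In compact regions there are known obstructions to the existence of smooth equilibria with a given topology. They are due to Cieliebak and Volkov \cite{CV} and to Enciso and Peralta-Salas \cite{EP}, and they rely on field lines which stay in the region for all time. They do not apply to a field whose lines run from the boundary to the boundary. In the opposite direction, Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} proved that on the three-torus the closure of every topological class contains H\"older continuous weak equilibria.

In this paper we prove that loss of equilibrium does occur in three dimensions. For example, let $B_0$ be the potential field of two round, well separated sunspots. This field is smooth and has no zeros. We show that after a suitable smooth, compactly supported motion of its footpoints there is no solution of \eqref{eq:mhs}--\eqref{eq:bc} with the resulting topology, stable or unstable. In contrast to \cite{EPP}, there is not even a continuous weak solution in the $L^2$ closure of the class. For the fluxes which we call convex, the motion can be taken to be finitely many full turns of one polarity. For a larger class of fluxes, including the two round spots, we determine the outcome of energy minimization after such turns: every minimizing sequence converges strongly to the open field. The relaxed state thus has a tangential discontinuity, as in the theories of Parker \cite{Par} and Moffatt \cite{Mof}. To our knowledge these are the first proofs of loss of equilibrium, and of opening at finite twist, which do not assume that the solutions are symmetric.

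The proof compares two bounds for a weighted energy. The first, which we call the \emph{lower bound}, does not use \eqref{eq:mhs}. It says that if every field line which returns to the boundary links enough flux, then the field has more energy than the open field. A line which closes at distance $R$ saves energy of order $1/R$ per unit flux, and we show that its linking costs more than this. The bound is related to Arnold's inequality \cite{Arn} and to its version for field line helicity due to Yeates and Hornig \cite{YH}. The constants in those inequalities degenerate as the domain becomes unbounded. We avoid this by giving each line its own weight, and by estimating the distance to the open field instead of the full energy. The second bound, the \emph{virial bound}, says that an equilibrium has at most the weighted energy of the open field. It is a variant of the virial argument of \cite{Aly84}, with a multiplier directed along the open field lines. Playing a virial identity against an energy inequality is a known way to prove uniqueness, see Knops and Stuart \cite{KS} and Aly \cite{Aly05}. Here the only field allowed by both bounds is discontinuous.

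Section 2 contains the definitions. In Section 3 we state the main result and deduce it from three auxiliary theorems. The lower bound is proved in Section 4 and the virial bound in Section 5. In Section 6 we construct minimizing sequences. In Section 7 we show that every flux under consideration can be made convex, and we give potential fields which satisfy our hypotheses.

\section{Fluxes, Fields and Field Lines}

We identify $\partial\Omega$ with $\R^2$ and write $x=(x',x_3)$ and $\jb{x}=(1+|x|^2)^{1/2}$. The norm of $L^2(\Omega)$ is denoted by $\|\cdot\|$, and the energy is $E(B)=\|B\|^2$. The symbol $\lesssim$ denotes an inequality up to a constant factor, and $\simeq$ a two-sided one. All diffeomorphisms preserve orientation.

\begin{definition}
A nonzero function $f\in C_c^\infty(\R^2)$ with integral zero is a \emph{bipolar flux} if there is a set $D$, the image of the unit disc under a smooth diffeomorphism of $\R^2$, such that $f\geq0$ in $D$, $f\leq0$ outside $D$, and $f=0$ near $\partial D$. We put $\Phi=\int_Df$ and $\Sigma_\pm=\{\pm f>0\}$. The set of $B\in C^1(\Ob;\R^3)\cap L^2$ satisfying \eqref{eq:div} and \eqref{eq:bc} is denoted by $\cX_f$.
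\end{definition}

This includes two separate spots, and also a spot surrounded by a ring of opposite polarity. Note that $|f|$ is smooth. Every $B$ in $\cX_f$, and every weak $L^2$ limit of such fields, satisfies
\begin{equation}\label{eq:weakdiv}
\int_\Omega B\cdot\nabla\varphi\,dx=-\int_{\R^2}f\varphi\,da\qquad\text{for all }\varphi\in C_c^1(\Ob).
\end{equation}

A $C^1$ diffeomorphism $\Psi$ of $\Ob$ acts on fields by
\[
(\Psi_*B)\circ\Psi=\frac{D\Psi\,B}{\det D\Psi}.
\]
This is the push-forward of the flux form $\iota_B\,dx$. It takes field lines to field lines and preserves the flux through surfaces. If $h$ is the restriction of $\Psi$ to $\partial\Omega$, the new boundary flux is $h_*f=(f/\det Dh)\circ h^{-1}$, which is again bipolar when $h$ is smooth.

\begin{definition}
A \emph{footpoint motion} is the time-one map $h$ of a smooth, compactly supported, time-dependent vector field on $\R^2$. For $B_0\in\cX_f$ the \emph{topological class} $\cC(B_0,h)$ is the set of all $B\in\cX_{h_*f}$ of the form $\Psi_*B_0$, where $\Psi$ is a $C^1$ diffeomorphism of $\Ob$ equal to $h$ on $\partial\Omega$.
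\end{definition}

The basic example is a full turn of the positive polarity. Transfer polar coordinates $(r,\theta)$ by the diffeomorphism which defines $D$, and choose $\epsilon$ so small that $f=0$ near the annulus $|r-1|\leq\epsilon$. Let $\zeta$ be smooth, with $\zeta=1$ for $r\leq1-\epsilon$ and $\zeta=0$ for $r\geq1+\epsilon$. We set
\begin{equation}\label{eq:tau}
\tau(r,\theta)=(r,\theta+2\pi\zeta(r)).
\end{equation}

\begin{definition}\label{def:lines}
Let $B\in\cX_f$. For $a\in\Sigma_\pm$ let $\gamma_a(t)$, $0\leq t<T(a)$, be the integral curve of $\pm B$ starting at $a$, continued for as long as it exists and stays in $\Omega$. Let $\Sigma$ be the set of $a\in\Sigma_+$ for which $T(a)<\infty$ and $\gamma_a$ ends at a point $b(a)\in\Sigma_-$. We call these lines \emph{anchored}. For $a\in\Sigma$ the \emph{line helicity} $\cA_B(a)$ is the flux of $B$ through a surface (a Lipschitz chain in $\Ob$) spanning the loop formed by $\gamma_a$ and the segment $[b(a),a]$.
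\end{definition}

By Stokes' theorem $\cA_B(a)$ is the circulation around this loop of any $C^1$ vector potential of $B$. It is a version of the field line helicity of Berger \cite{Ber}. The facts we need about integration along field lines are collected in Lemma \ref{lem:lines} in the appendix.

Next we introduce the potential field of the unsigned flux,
\begin{equation}\label{eq:uV}
u(x)=\frac1{2\pi}\int_{\R^2}\frac{|f(a)|}{|x-a|}\,da,\qquad V=-\nabla u.
\end{equation}
These functions are smooth on $\Ob$. We have $V_3>0$ in $\Omega$ and $V_3=|f|$ on $\partial\Omega$. Moreover
\begin{equation}\label{eq:asym}
u\simeq\jb{x}^{-1}\ \text{ on }\Ob,\qquad u=\frac{\Phi}{\pi|x|}+O(|x|^{-2})\ \text{ as }|x|\to\infty,
\end{equation}
and the expansion can be differentiated. We write $\bar u=\max u$. If $G\in C^1([0,\bar u])$ and $G(0)=0$, integration by parts gives
\begin{equation}\label{eq:green}
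\int_\Omega G'(u)|V|^2\,dx=\int_{\R^2}G(u)|f|\,da.
\end{equation}

\begin{definition}
Let $\Omega_\pm\subset\Omega$ be the disjoint open sets swept out by the lines of $V$ which start in $\Sigma_\pm$. The \emph{open field} is $\Bo=\pm V$ in $\Omega_\pm$. We say that $f$ is \emph{nondegenerate} if $\nabla V$ is invertible at every zero of $V$ in $\Ob$. We say that $f$ is \emph{convex} if, at every point of $\Ob$,
\begin{equation}\label{eq:convex}
V\neq0\qquad\text{and}\qquad\xi\cdot(\nabla V)\xi>0\ \text{ for all nonzero }\xi\perp V.
\end{equation}
\end{definition}

Condition \eqref{eq:convex} says that the level surfaces of $u$ have positive principal curvatures. A convex flux is in particular nondegenerate.

\begin{lemma}\label{lem:open}
(i) The set $\Omega_+\cup\Omega_-$ has full measure in $\Omega$. Hence $E(\Bo)=E(V)$.

(ii) The field $\Bo$ does not agree almost everywhere with a continuous field in $\Omega$.

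(iii) If $s\in L^\infty(\Omega)$ and $B=sV$ satisfies \eqref{eq:weakdiv}, then $B=\Bo$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:lines} to $V$, which has no anchored lines. Almost every line starting at a point $a$ with $f(a)\neq0$ is unbounded, so $u$ decreases from $u(a)$ to $0$ along it. Therefore the integral of $|V|^2$ over $\Omega_+\cup\Omega_-$ is $\int u|f|$. By \eqref{eq:green} this is the integral over all of $\Omega$. Since $V\neq0$ in $\Omega$, (i) follows.

If (ii) failed, $(\Bo)_3/V_3$ would be a continuous function on the connected set $\Omega$ with range $\{-1,1\}$.

For (iii) use the footpoint $a$ and the time $t$ along $V$ as coordinates on $\Omega_\pm\cup\Sigma_\pm$. For $\varphi$ with compact support in this set, \eqref{eq:weakdiv} becomes
\[
\iint(s-\sgn f(a))\,\partial_t\varphi\,|f(a)|\,dt\,da=0.
\]
Since $\varphi$ need not vanish at $t=0$, every test function is of the form $\partial_t\varphi$. Thus $s=\pm1$ almost everywhere in $\Omega_\pm$.
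\end{proof}

Finally, for divergence free fields \eqref{eq:mhs} is equivalent to $\divv\mathsf S=0$, where
\[
\mathsf S=\left(p+\tfrac12|B|^2\right)I-B\otimes B.
\]

\begin{definition}
A field $B\in L^2(\Omega;\R^3)$ satisfying \eqref{eq:weakdiv} is a \emph{weak equilibrium} with flux $f$ if the following two conditions hold. First, $\divv\mathsf S=0$ in $\mathcal D'(\Omega)$ for some $p\in L^1(\Omega)$ with $p\geq0$. Second, there is a boundary value $B^\partial\in L^2_{\mathrm{loc}}(\R^2;\R^3)$ with $B^\partial_3=f$ such that
\[
\lim_{\epsilon\to0}\frac1\epsilon\int_0^\epsilon\int_K|B(a,z)-B^\partial(a)|^2\,da\,dz=0\qquad\text{for all compact }K\subset\R^2.
\]
\end{definition}

The second condition is automatic if $B$ is continuous up to the boundary. The definition also allows current sheets.

\section{Main Result}

Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $f$ be a bipolar flux, and let $B_0\in\cX_f$ be a smooth field with
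\begin{equation}\label{eq:B0}
|B_0(x)|\lesssim\jb{x}^{-3}\qquad\text{and}\qquad\sup_{\Sigma}|\cA_{B_0}|<\infty.
\end{equation}

(i) If $f$ is nondegenerate, there is an $N_0$ such that the following holds for every integer $N$ with $|N|\geq N_0$ and for $\cC=\cC(B_0,\tau^N)$. We have
\[
E(B)>E(\Bo)\ \text{ for all }B\in\cC,\qquad\inf_{\cC}E=E(\Bo),
\]
and every minimizing sequence in $\cC$ converges to $\Bo$ in $L^2(\Omega)$.

(ii) If $f$ is convex, $N_0$ can be chosen so that, in addition, every weak equilibrium in the $L^2$ closure of $\cC$ equals $\Bo$. In particular $\cC$ contains no solution of \eqref{eq:mhs}--\eqref{eq:bc} with $0\leq p\in L^1(\Omega)$, and its closure contains no continuous weak equilibrium.

(iii) For every bipolar $f$ there is a footpoint motion $h$ such that the conclusions of (i) and (ii) hold for $\cC=\cC(B_0,h)$, with $\Bo$ the open field of $h_*f$.
\end{theorem}

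\begin{remark}
In Section \ref{sec:examples} we show that the potential field satisfies \eqref{eq:B0} if it has no zeros on $\supp f$. Parts (i) and (iii) apply to the potential field of two distant round spots. Part (ii) applies to certain axisymmetric potential fields, for which the motion is a rigid rotation of the central spot. In these examples $B_0$ is itself an equilibrium.
\end{remark}

\begin{remark}
For a nondegenerate flux which is not convex, part (i) only excludes equilibria with energy at most $E(\Bo)$. We do not know whether others can exist. The separation of the polarities is needed so that every anchored line gets twisted. The unboundedness of $\Omega$ is also essential, and the theorem makes no claim about Parker's problem between two plates \cite{Par}.
\end{remark}

\begin{remark}
The deformations $\Psi$ are not required to preserve volume, and nothing is assumed about them at infinity. The nonexistence statements therefore also hold for any more restrictive notion of topological equivalence.
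\end{remark}

\subsection{Proof of the Main Result}

By a \emph{weight} for $f$ we mean a triple $(M,G,\mu)$, where $0<\mu\leq1$, $G\in C^1([0,\bar u])$, and $M$ is a bounded continuous field of symmetric matrices on $\Ob$, such that
\begin{equation}\label{eq:weight}
G(0)=0,\qquad\mu\leq G'\leq1,\qquad M\geq\mu I,\qquad MV=G'(u)V.
\end{equation}
We write $E_M(B)=\int_\Omega MB\cdot B\,dx$. By \eqref{eq:green},
\begin{equation}\label{eq:EMV}
E_M(\Bo)=E_M(V)=\int_{\R^2}G(u)|f|\,da.
\end{equation}
The choice $M=I$, $G(t)=t$, $\mu=1$ is always a weight, and gives the usual energy. We also put
\[
d(B)=\big\|\min\{|B-V|,|B+V|\}\big\|.
\]
This function is continuous on $L^2$. By Lemma \ref{lem:open}, if $B$ satisfies \eqref{eq:weakdiv} and $d(B)=0$, then $B=\Bo$.

The proof rests on the next three theorems.

\begin{theorem}\label{thm:lower}
Let $f$ be nondegenerate and let $(M,G,\mu)$ be a weight. There is a constant $H$, depending only on $f$ and $\mu$, such that every $B\in\cX_f$ with $|\cA_B|\geq H$ on $\Sigma$ satisfies
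\begin{equation}\label{eq:lower}
E_M(B)\geq E_M(\Bo)+\frac\mu2\,d(B)^2.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:virial}
If $f$ is convex, there is a weight $(M,G,\mu)$ such that every weak equilibrium $B$ with flux $f$ satisfies $E_M(B)\leq E_M(\Bo)$.
\end{theorem}

\begin{theorem}\label{thm:stretch}
If $f$ is bipolar and $B\in\cX_f$ is smooth with $|B|\lesssim\jb{x}^{-3}$, then the infimum of $E$ over $\cC(B,\mathrm{id})$ is at most $E(\Bo)$.
\end{theorem}

They are proved in Sections \ref{sec:lower}, \ref{sec:virial} and \ref{sec:stretch}. To apply the first one we need to know how the line helicity depends on the footpoint motion.

\begin{lemma}\label{lem:twist}
Let $B\in\cC(B_0,h)$. The anchored lines of $B$ start exactly at the points $h(a)$, where $a$ is the starting point of an anchored line of $B_0$. The difference $\cA_B(h(a))-\cA_{B_0}(a)$ is bounded in terms of $f$ and $h$. If $h=\tau^N$, it equals $-N\Phi$.
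\end{lemma}

\begin{proof}
Write $B=\Psi_*B_0$. The first claim holds because $\Psi$ takes field lines to field lines. Let $\alpha$ be a smooth one-form on $\R^2$ with $d\alpha=f\,da$. Let $b=b(a)$, and let $S$ span the loop $\gamma_a+[b,a]$ of $B_0$. The flux of $B$ through $\Psi(S)$ is $\cA_{B_0}(a)$. To span the corresponding loop of $B$ we add to $\Psi(S)$ a chain in $\partial\Omega$ with boundary $[h(b),h(a)]-h([b,a])$. Hence
\[
\cA_B(h(a))-\cA_{B_0}(a)=\int_{[h(b),h(a)]}h_*\alpha-\int_{[b,a]}\alpha,
\]
which is bounded for $a,b\in\supp f$.

The map $\tau^N$ is the identity outside the annulus in \eqref{eq:tau}, so it fixes $a$ and $b$. Near the annulus $\alpha$ is closed, and $\alpha=\frac{\Phi}{2\pi}d\theta+d\chi$ for a smooth function $\chi$. Thus
\[
\tau^N_*\alpha-\alpha=d\big(-N\Phi\,\zeta+\chi\circ\tau^{-N}-\chi\big)\qquad\text{on }\R^2,
\]
where $\chi\circ\tau^{-N}-\chi$ is extended by zero. Since $\zeta=1$ at $a$ and $\zeta=0$ at $b$, the integral over $[b,a]$ is $-N\Phi$.
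\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A footpoint motion $h$, with isotopy $h_t$, extends to the smooth compactly supported diffeomorphism $\Psi_h(x)=(h_{\vartheta(x_3)}(x'),x_3)$. Here $\vartheta$ is a cutoff function with values in $[0,1]$ and $\vartheta(0)=1$. The field $(\Psi_h)_*B_0$ is smooth, it satisfies \eqref{eq:B0} by Lemma \ref{lem:twist}, and
\begin{equation}\label{eq:compose}
\cC(B_0,h'\circ h)=\cC((\Psi_h)_*B_0,h')
\end{equation}
for every footpoint motion $h'$.

(i) Let $H$ be given by Theorem \ref{thm:lower} with $M=I$. Choose $N_0$ with $N_0\Phi\geq H+\sup|\cA_{B_0}|$. By Lemma \ref{lem:twist}, every $B\in\cC$ satisfies
\begin{equation}\label{eq:gap}
E(B)\geq E(\Bo)+\tfrac12d(B)^2.
\end{equation}
Here $d(B)>0$, because $B$ is continuous and $\Bo$ is not. Theorem \ref{thm:stretch} and \eqref{eq:compose} show that the infimum is $E(\Bo)$.

Let $B_n$ be a minimizing sequence. By \eqref{eq:gap} there are measurable functions $\sigma_n$ with values $\pm1$ such that $\|B_n-\sigma_nV\|\to0$. Every weak limit point of $B_n$ therefore has the form $sV$ with $|s|\leq1$, and it satisfies \eqref{eq:weakdiv}. By Lemma \ref{lem:open}, $B_n$ converges weakly to $\Bo$. The norms converge as well, so the convergence is strong.

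(ii) Take the weight from Theorem \ref{thm:virial}, and increase $N_0$ so that \eqref{eq:lower} holds on $\cC$ for this weight too. By continuity it holds on the $L^2$ closure of $\cC$. A weak equilibrium $B$ in the closure then has $d(B)=0$, so $B=\Bo$.

(iii) By Proposition \ref{prop:convex} below there is a footpoint motion $h_1$ such that $(h_1)_*f$ is convex. Apply (i) and (ii) to $(\Psi_{h_1})_*B_0$, with $\tau$ the full turn associated with this flux. By \eqref{eq:compose} we can take $h=\tau^{N_0}\circ h_1$.
\end{proof}

\section{Lower Bound}\label{sec:lower}

Here we prove Theorem \ref{thm:lower}. We fix $B\in\cX_f$. Throughout the section the implicit constants depend only on $f$.

\subsection{Energy Along the Field Lines}

Let $\sigma=1$ where $B\cdot V\geq0$ and $\sigma=-1$ elsewhere. Put $\tilde B=B-\sigma V$, so that
\begin{equation}\label{eq:Btilde}
|\tilde B|^2=|B|^2-2|B\cdot V|+|V|^2,\qquad\|\tilde B\|=d(B).
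\end{equation}
Along a line of $\pm B$ we have $|du|=|B\cdot V|\,dt$. For $a\in\Sigma$ let $w(a)$ be the minimum of $u$ on $\gamma_a$, endpoints included, and let
\[
e(a)=\int_{\gamma_a}|du|-\big(u(a)+u(b(a))-2w(a)\big)\geq0.
\]
Thus $1/w$ measures how far the line extends, and $e$ measures how much it goes back and forth.

Split $\gamma_a$ at a point where $u=w(a)$. Write $|du|=-du+2(du)_+$ on the first part and $|du|=du+2(du)_-$ on the second. For every continuous function $k$ on $[w(a),\bar u]$ this gives
\begin{equation}\label{eq:var}
\int_{\gamma_a}k(u)\,|du|=\int_{w(a)}^{u(a)}k(t)\,dt+\int_{w(a)}^{u(b(a))}k(t)\,dt+\int_{\gamma_a}k(u)\,d\nu_a,
\end{equation}
where $\nu_a$ is a nonnegative measure of total mass $e(a)$.

All the estimates will be in terms of the three numbers
\[
X=\|\tilde B\|^2,\qquad Y=\int_\Sigma e f\,da,\qquad W=\int_\Sigma w f\,da.
\]
They are finite, since $Y\leq\int_\Omega|B\cdot V|\,dx$ by Lemma \ref{lem:lines}. We also regard $w$ as a function on $\Omega$, equal to $w(a)$ on each anchored line $\gamma_a$ and to zero elsewhere. It is measurable, and
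\begin{equation}\label{eq:w}
0\leq w\leq u\lesssim\jb{x}^{-1}.
\end{equation}

\begin{lemma}\label{lem:energy}
For every weight we have $E_M(B)-E_M(\Bo)\geq\mu(X+Y)-4W$.
\end{lemma}

\begin{proof}
By \eqref{eq:weight},
\[
MB\cdot B-MV\cdot V=M\tilde B\cdot\tilde B+2\big(G'(u)|B\cdot V|-G'(u)|V|^2\big).
\]
The first term on the right has integral at least $\mu X$. Take $k=G'$ in \eqref{eq:var}. Since $G(w)\leq w$, we get for $a\in\Sigma$
\[
\int_{\gamma_a}G'(u)\,|du|\geq G(u(a))+G(u(b(a)))-2w(a)+\mu e(a).
\]
For almost every remaining footpoint $a$, of either polarity, the line $\gamma_a$ is unbounded by Lemma \ref{lem:lines}. On such a line $\inf u=0$, so the integral is at least $G(u(a))$. Integrating over the footpoints with the same lemma gives
\[
\int_\Omega G'(u)|B\cdot V|\,dx\geq\int_{\R^2}G(u)|f|\,da-2W+\mu Y.
\]
The claim now follows from \eqref{eq:green}.
\end{proof}

\begin{lemma}\label{lem:weighted}
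We have $\displaystyle\int_\Omega\big(\jb{x}^2w^2+w\big)|V|^2\,dx\lesssim X+Y+W$.
\end{lemma}

\begin{proof}
By \eqref{eq:asym} it suffices to estimate $\int\rho|V|^2$, where $\rho=w^2/u^2+w$. We have $\rho\leq1+\bar u$, and $|V|^2\leq|\tilde B|^2+2|B\cdot V|$ by \eqref{eq:Btilde}. Hence
\[
\int_\Omega\rho|V|^2\,dx\leq(1+\bar u)X+2\int_\Sigma\Big(\int_{\gamma_a}\rho\,|du|\Big)f\,da.
\]
On $\gamma_a$ we use \eqref{eq:var} with $k(t)=w(a)^2/t^2+w(a)$. On $[w(a),\bar u]$ this function is at most $1+\bar u$, and its integral is at most $(1+\bar u)w(a)$. The inner integral above is therefore at most $(1+\bar u)(2w(a)+e(a))$.
\end{proof}

\subsection{Choice of Vector Potential}

We need a vector potential of $B$ whose main part is nearly orthogonal to $V$ at infinity and vanishes at the zeros of $V$. Nothing is known about the sign $\sigma$ except that it is measurable, so the estimates must not depend on it.

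\begin{lemma}\label{lem:gauge}
There is an $A\in C^1(\Ob;\R^3)$ with $\curl A=B$ and $|e_3\times A|\lesssim1$ on $\partial\Omega$, which can be written as $A=A^0+A^1$ with
\begin{equation}\label{eq:gauge}
|A^0|\lesssim\jb{x}|V|,\qquad|A^0\cdot V|\lesssim|V|^2,\qquad\big\|\jb{x}^{-1}A^1\big\|^2\lesssim X.
\end{equation}
\end{lemma}

\begin{proof}
Since $f$ has compact support and integral zero, we can fix $P\in C_c^\infty(\R^3;\R^3)$ with $(\curl P)_3=f$ on $\partial\Omega$. In $\Omega$ put
\[
F^0=\sigma V-\curl P,\qquad F^1=\tilde B,\qquad F=F^0+F^1=B-\curl P.
\]
Extend these fields to $\R^3$ so that the first two components are even in $x_3$ and the third is odd. As $F_3=0$ on $\partial\Omega$, the extension of $F$ is locally Lipschitz and divergence free. Let
\[
K[F](x)=\frac1{4\pi}\int_{\R^3}\frac{F(y)\times(x-y)}{|x-y|^3}\,dy
\]
be the Biot--Savart integral. It converges absolutely for all three fields, since they are locally bounded and square integrable. We have $K[F]\in C^1$ and $\curl K[F]=F$. By symmetry the first two components of $K[F]$ are odd in $x_3$, so they vanish on $\partial\Omega$.

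Set $A^1=K[F^1]$. Hardy's inequality and Plancherel's theorem give
\[
\big\||x|^{-1}A^1\big\|_{L^2(\R^3)}\leq2\|\nabla A^1\|_{L^2(\R^3)}\leq2\|F^1\|_{L^2(\R^3)},
\]
which is the last estimate in \eqref{eq:gauge}.

By \eqref{eq:asym} we have $|F^0(y)|+|y\times F^0(y)|\lesssim\jb{y}^{-2}$. Also
\[
x\cdot\big(F^0(y)\times(x-y)\big)=(x-y)\cdot\big(y\times F^0(y)\big).
\]
It follows that
\begin{equation}\label{eq:far}
|K[F^0](x)|+|x\cdot K[F^0](x)|\lesssim\int_{\R^3}\frac{dy}{|x-y|^2\jb{y}^2}\lesssim\jb{x}^{-1}.
\end{equation}

It remains to correct the potential at the zeros of $V$. By nondegeneracy and \eqref{eq:asym} there are finitely many zeros $x_j$. They lie on $\partial\Omega$, and $f(x_j)=0$. We have $|V|\gtrsim|x-x_j|$ near $x_j$, and $|V|\simeq\jb{x}^{-2}$ away from the zeros. Fix cutoff functions $\zeta_j\in C_c^\infty(\R^3)$ with disjoint supports and $\zeta_j=1$ near $x_j$. The vector $c_j=-\curl P(x_j)$ is horizontal, so it is unchanged by the reflection. Hence $F^0_j=F^0-c_j\zeta_j$ satisfies
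\[
|F^0_j(y)|\lesssim\min\{|y-x_j|,\jb{y}^{-2}\}\qquad\text{on }\R^3.
\]
For $r=|x-x_j|\leq1$ we obtain
\begin{align*}
|K[F^0_j](x)-K[F^0_j](x_j)|&\lesssim r\int_{|y-x_j|<2r}\Big(\frac1{|x-y|^2}+\frac1{|x_j-y|^2}\Big)dy\\
&\qquad+r\int_{|y-x_j|>2r}\frac{|F^0_j(y)|}{|y-x_j|^3}\,dy\ \lesssim\ r.
\end{align*}
Since $K[c_j\zeta_j]$ is a fixed smooth field, $\hat A=P+K[F^0]$ satisfies $|\hat A(x)-\hat A(x_j)|\lesssim|x-x_j|$ near $x_j$. Define
\[
\chi(x)=\sum_j\zeta_j(x)\,\hat A(x_j)\cdot(x-x_j),\qquad A^0=\hat A-\nabla\chi.
\]
Then $|\nabla\chi|\lesssim1$, and $|A^0|\lesssim|V|$ on any fixed bounded set. For large $|x|$, \eqref{eq:far} and \eqref{eq:asym} give $|A^0|\lesssim|x|^{-1}$ and $|A^0\cdot V|\lesssim|x|^{-4}$. This proves \eqref{eq:gauge}. Finally, $A=P+K[F]-\nabla\chi$ has curl $B$, and its tangential part on $\partial\Omega$ is that of $P-\nabla\chi$.
\end{proof}

\subsection{Estimate of the Line Helicity}

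\begin{proposition}\label{prop:helicity}
There is a constant $C_0$, depending only on $f$, such that
\[
\int_\Sigma w\,|\cA_B|\,f\,da\leq C_0(X+Y+W).
\]
\end{proposition}

\begin{proof}
Compute $\cA_B$ with the potential from Lemma \ref{lem:gauge}. The segment $[b(a),a]$ has bounded length, so its contribution is bounded. Since $w$ is constant on each anchored line, Lemma \ref{lem:lines} gives
\[
\int_\Sigma w|\cA_B|f\,da\lesssim W+\int_\Omega w\,|A\cdot B|\,dx.
\]
Insert $A=A^0+A^1$ and $B=\sigma V+\tilde B$. By \eqref{eq:w} and \eqref{eq:gauge}, the four resulting terms satisfy
\begin{align*}
\int w|A^0\cdot V|&\lesssim\int w|V|^2,&
\int w|A^0||\tilde B|&\lesssim\|\jb{x}wV\|\,\|\tilde B\|,\\
\int w|A^1||V|&\leq\|\jb{x}^{-1}A^1\|\,\|\jb{x}wV\|,&
\int w|A^1||\tilde B|&\lesssim\|\jb{x}^{-1}A^1\|\,\|\tilde B\|.
\end{align*}
Each right hand side is $\lesssim X+Y+W$ by \eqref{eq:gauge} and Lemma \ref{lem:weighted}.
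\end{proof}

Now set $H=C_0(1+8/\mu)$. If $|\cA_B|\geq H$ on $\Sigma$, the proposition gives $HW\leq C_0(X+Y+W)$, that is,
\[
4W\leq\frac\mu2(X+Y).
\]
Inserting this in Lemma \ref{lem:energy} gives \eqref{eq:lower}, and Theorem \ref{thm:lower} is proved.

\section{Virial Bound}\label{sec:virial}

We turn to Theorem \ref{thm:virial}, and assume that $f$ is convex.

\subsection{Construction of the Weight}

Let $n=V/|V|$. Let $\kappa_1,\kappa_2>0$ be the principal curvatures of the level surfaces of $u$, that is, the eigenvalues of the quadratic form $\nabla V/|V|$ on $V^\perp$. The continuous functions
\[
\lambda_i=\frac{u\kappa_i}{|V|}
\]
are positive on $\Ob$, and by \eqref{eq:asym} they tend to $1$ at infinity. We can therefore choose $\beta\in(0,\frac12]$ and $t_0>0$ such that $\lambda_i\geq\beta$ everywhere and $\lambda_i\geq\frac34$ where $u\leq2t_0$.

Let $\omega$ be a smooth function with values in $[\beta,1]$, equal to $1$ for $t\leq t_0$ and to $\beta$ for $t\geq2t_0$. Define $G$ by
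\[
G(t)=t\ \text{ for }0\leq t\leq t_0,\qquad tG'(t)=\omega(t)G(t),
\]
and put $\mu=\beta G(\bar u)/\bar u$. The quotient $G(t)/t$ is positive and nonincreasing, so $\mu\leq G'\leq1$ on $[0,\bar u]$. Set
\[
g=\frac{G(u)}{|V|^2},\qquad Z=gV,\qquad M=(\divv Z)I-\nabla Z-(\nabla Z)^T.
\]
The field $Z$ is smooth on $\Ob$. By \eqref{eq:asym}, $|Z|\lesssim\jb{x}$ and $\nabla Z$ is bounded.

\begin{lemma}
The triple $(M,G,\mu)$ is a weight, and $\divv Z>0$.
\end{lemma}

\begin{proof}
The matrix $\nabla V$ is symmetric and has trace zero. Hence $\divv Z=V\cdot\nabla g$ and
\[
M=(V\cdot\nabla g)I-V\otimes\nabla g-\nabla g\otimes V-2g\nabla V.
\]
It follows that
\[
MV=-|V|^2\nabla g-g\nabla|V|^2=-\nabla G(u)=G'(u)V.
\]
In particular $M$ leaves $V^\perp$ invariant. From $n\cdot\nabla|V|=n\cdot(\nabla V)n=-|V|(\kappa_1+\kappa_2)$ we get
\[
V\cdot\nabla g=-G'(u)+\frac{2G(u)}{|V|}(\kappa_1+\kappa_2).
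\]
The eigenvalues of $M$ on $V^\perp$ are obtained by subtracting $2g|V|\kappa_1$ or $2g|V|\kappa_2$ from this number. So they are
\[
\frac{2G(u)\kappa_i}{|V|}-G'(u)=\frac{G(u)}u\big(2\lambda_i-\omega(u)\big),\qquad i=1,2.
\]
The last factor is at least $\frac12$ where $u\leq2t_0$, and at least $\beta$ elsewhere. Thus $M\geq\mu I$. Finally $\divv Z=\operatorname{tr}M>0$.
\end{proof}

\subsection{The Estimate}

Let $B$ be a weak equilibrium. Let $\chi_R(x)=\chi(x/R)$, where $\chi\in C_c^\infty(\R^3)$, $0\leq\chi\leq1$, and $\chi=1$ near the origin. Since $\mathsf S\in L^1$, the equation $\divv\mathsf S=0$ can be tested with any compactly supported Lipschitz field which vanishes on $\partial\Omega$. We use $\min\{x_3/\epsilon,1\}\chi_RZ$ and get
\[
\int_\Omega\min\Big\{\frac{x_3}\epsilon,1\Big\}\,\mathsf S:\nabla(\chi_RZ)\,dx
=\frac1\epsilon\int_{0<x_3<\epsilon}\chi_R\,g\Big(B_3\,B\cdot V-\big(p+\tfrac12|B|^2\big)V_3\Big)dx.
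\]
The term containing $p$ on the right is nonpositive, and we drop it. Letting $\epsilon\to0$ gives
\begin{align*}
\int_\Omega\mathsf S:\nabla(\chi_RZ)\,dx&\leq\int_{\R^2}\chi_R\,g\Big(f\,B^\partial\cdot V-\tfrac12|f||B^\partial|^2\Big)da\\
&\leq\frac12\int_{\R^2}g|V|^2|f|\,da=\frac12E_M(\Bo),
\end{align*}
where the last step is \eqref{eq:EMV}. The function $|Z||\nabla\chi_R|$ is bounded uniformly in $R$ and tends to zero pointwise. As $R\to\infty$ the left hand side therefore tends to
\[
\int_\Omega\mathsf S:\nabla Z\,dx=\int_\Omega p\,\divv Z\,dx+\frac12E_M(B)\geq\frac12E_M(B).
\]
This proves Theorem \ref{thm:virial}.

\section{Minimizing Sequences}\label{sec:stretch}

In this section we prove Theorem \ref{thm:stretch}. A thin layer at the boundary is stretched along the open field lines, and the rest of the field is pushed to a large distance. The idea of approaching the open field by stretching goes back to \cite{Aly91,Stu}.

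We first remove the tangencies of $V$ with the boundary. Let
\[
U=\frac{x+e_3}{|x+e_3|^3},\qquad V^\epsilon=V+\epsilon U,\qquad\epsilon>0.
\]
Then $V^\epsilon_3\geq\epsilon U_3>0$ on $\Ob$. The constants below may depend on $\epsilon$ and $B$. In the coordinates $x=((1+z)y,z)$, $y\in\R^2$, the lines of $U$ are given by $y=\text{const}$. By \eqref{eq:asym}, the field $\tilde V=V-\frac\Phi\pi U$ is $O(\jb{x}^{-3})$ and its gradient is $O(\jb{x}^{-4})$. The lines of $V^\epsilon$ solve
\[
\frac{dy}{dz}=v(y,z):=\frac{(\tilde V_1,\tilde V_2)-y\tilde V_3}{(1+z)V_3^\epsilon}.
\]
Since $U_3\simeq(1+z)\jb{x}^{-3}$, we have $|v|\lesssim\jb{y}(1+z)^{-2}$. For $y$ in a bounded set we also have $|\nabla_yv|\lesssim(1+z)^{-2}$. By Gr\"onwall's inequality the solutions starting in $\supp f$ exist for all $z\geq0$ and stay in a fixed disc.

Multiply $v$ by a cutoff function in $y$ which equals $1$ near this disc, and let $\eta_z$ be the resulting flow, with $\eta_0=\mathrm{id}$. The maps $\eta_z$ are uniformly bi-Lipschitz, they equal the identity outside a fixed disc, and $|\partial_z\eta_z^{-1}|\lesssim(1+z)^{-2}$. Put
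\[
\Pi_z(x')=\eta_z^{-1}\Big(\frac{x'}{1+z}\Big).
\]
If $\Pi_z(x')\in\supp f$, this is the footpoint of the line of $V^\epsilon$ through $(x',z)$.

Choose smooth nondecreasing functions $m_1$ and $m_2$ on $[0,\infty)$. Let $m_1(t)=t$ for $t\leq1$ and let $m_1$ be constant for $t\geq2$. Let $m_2=0$ for $t\leq2$ and $m_2'=1$ for $t\geq3$. For $R\geq1$ and $0\leq\delta\leq1$ define
\[
\Lambda(x',z)=\big(\Pi_{Rm_1(z/R)}(x'),\ \delta z+m_2(z/R)\big),\qquad
B_{R,\delta}=\operatorname{adj}(D\Lambda)\,B\circ\Lambda.
\]
The flux form of $B_{R,\delta}$ is the pull-back by $\Lambda$ of the flux form of $B$. If $\delta>0$, then $\Lambda$ is a smooth diffeomorphism of $\Ob$ which fixes $\partial\Omega$ pointwise, and $B_{R,\delta}=(\Lambda^{-1})_*B$.

For fixed $R$ we have $|\partial_{x'}\Lambda|\lesssim1$, $|\partial_z\Lambda|\lesssim\jb{x}$ and $\jb{\Lambda(x)}\gtrsim\jb{x}$, uniformly in $\delta$. Each entry of $\operatorname{adj}(D\Lambda)$ is at most linear in $\partial_z\Lambda$, so $|B_{R,\delta}|\lesssim\jb{x}^{-2}$. Hence $B_{R,\delta}\in\cC(B,\mathrm{id})$ for $\delta>0$. By dominated convergence, $E(B_{R,\delta})\to E(B_{R,0})$ as $\delta\to0$.

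Now let $\delta=0$. For $z\leq R$ we have $\Lambda=(\Pi_z(x'),0)$, so the flux form of $B_{R,0}$ is the pull-back of $f\,da$ by $(x',z)\mapsto\Pi_z(x')$. Where it does not vanish, the flux form of $V^\epsilon$ is the pull-back of $V_3^\epsilon\,da$ by the same map. Since $|f|\leq V_3^\epsilon$ on $\partial\Omega$, we get
\[
|B_{R,0}|\leq|V^\epsilon|\qquad\text{for }z\leq R.
\]
For $z\geq R$ we have $Rm_1(z/R)\simeq R$. So, with constants independent of $R$,
\[
|\partial_{x'}\Lambda|\lesssim R^{-1},\qquad|\partial_z\Lambda|\lesssim R^{-1}\jb{x/R},\qquad\jb{\Lambda(x)}\gtrsim\jb{x/R}.
\]
It follows that $|B_{R,0}|\lesssim R^{-2}\jb{x/R}^{-2}$ in this region. Altogether
\[
\inf_{\cC(B,\mathrm{id})}E\leq E(B_{R,0})\leq E(V^\epsilon)+\frac{C_\epsilon}R.
\]
We let $R\to\infty$ and then $\epsilon\to0$. As $E(V)=E(\Bo)$, this proves Theorem \ref{thm:stretch}.

\section{Convex Fluxes and Potential Fields}\label{sec:examples}

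We now prove the proposition used for part (iii) of Theorem \ref{thm:main}, and check that the hypotheses of the theorem are met by potential fields.

\subsection{Convex Fluxes}

A flux becomes convex if it is spread slowly over many length scales. At each scale the open field is then close to that of a point source.

\begin{proposition}\label{prop:convex}
For every bipolar flux $f$ there is a footpoint motion $h$ such that $h_*f$ is convex. If $f$ is radial and equal to a nonzero constant near the origin, then $h_*f$ can be taken radial.
\end{proposition}

\begin{proof}
\emph{Step 1: normalization.} After a translation of the coordinates, $f_0:=|f(0)|>0$. The map
\[
a\mapsto\Big(f_0^{-1}\int_0^{a_1}|f(s,a_2)|\,ds,\ a_2\Big)
\]
differs from the identity by $O(|a|^2)$, and it pushes $|f|\,da$ forward to $f_0\,da$ near the origin. Cutting off the difference at a small scale gives a compactly supported map which is $C^1$ close to the identity. It is a footpoint motion, by linear interpolation. So we may assume that $|f|=f_0$ for $|a|^2\leq2c$, with some $c>0$.

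\emph{Step 2: spreading the flux.} Let $Q$ be smooth and nondecreasing, zero on $(-\infty,1]$, constant on $[2,\infty)$, and so large that $\supp f\subset\{|a|^2<2cQ(2)\}$. For small $\delta>0$ put
\[
\varrho(r)^2=2c\big(1-\jb{r}^{-1}+Q(\delta\log r)\big),\qquad0\leq r\leq e^{2/\delta}.
\]
Extend $\varrho$ smoothly so that $\varrho'>0$ and $\varrho(r)=r$ for large $r$. Near $r=0$ the quotient $\varrho(r)/r$ is a smooth positive function of $r^2$. Thus $h^{-1}(a)=\varrho(|a|)a/|a|$ defines a smooth diffeomorphism. Interpolating linearly between $\varrho(r)$ and $r$ shows that $h$ is a footpoint motion. The Jacobian of $h^{-1}$ is $\varrho\varrho'/r$, so
\[
q_\delta(a):=\frac{|h_*f(a)|}{cf_0}=\frac{|f(h^{-1}(a))|}{f_0}\Big(\jb{a}^{-3}+\frac{\delta Q'(\delta\log|a|)}{|a|^2}\Big).
\]
This function equals $\jb{a}^{-3}$ for $|a|\leq e^{1/\delta}$ and vanishes for $|a|\geq e^{2/\delta}$. In between, $\varrho$ is bounded above and below and $(r\partial_r)^j\varrho$ is bounded for each $j$, uniformly in $\delta$. Since $\jb{a}^{-1}\leq\delta$ for $|a|\geq e^{1/\delta}$, we conclude that
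\begin{equation}\label{eq:symbol}
\big|\nabla^j\big(q_\delta-\jb{a}^{-3}\big)\big|\lesssim\delta\jb{a}^{-2-j},\qquad j=0,1,2.
\end{equation}
Moreover $q_\delta\geq0$, and $\int q_\delta$ does not depend on $\delta$.

\emph{Step 3: convexity.} Write $V[q]$ for the field in \eqref{eq:uV} with $|f|$ replaced by $q$. We have $V[\jb{a}^{-3}]=U$. We use the standard Schauder estimate for the single layer potential: if $K\subset\Ob$ is compact and $O\subset\R^2$ is a bounded open neighbourhood of $K\cap\partial\Omega$, then
\begin{equation}\label{eq:schauder}
\sup_K\big(|V[q]|+|\nabla V[q]|\big)\lesssim\|q\|_{C^2(O)}+\int_{\R^2}|q|\jb{a}^{-2}\,da.
\end{equation}
Condition \eqref{eq:convex} is an open condition on the pair $(V,\nabla V)$. It is invariant under scaling, and it holds for the field of a point source. Suppose that it fails for $V[q_{\delta_n}]$ at $x_n\in\Ob$, with $\delta_n\to0$. If $x_n$ has a bounded subsequence we get a contradiction, since $V[q_{\delta_n}]\to U$ in $C^1_{\mathrm{loc}}(\Ob)$ by \eqref{eq:symbol} and \eqref{eq:schauder}.

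Otherwise $r_n=|x_n|\to\infty$. Put $\hat q_n(a)=r_n^2q_{\delta_n}(r_na)$, so that $V[\hat q_n](x)=r_n^2V[q_{\delta_n}](r_nx)$. Let $0\leq\chi\leq1$ be a cutoff function supported in $|a|<\frac12$ and equal to $1$ near the origin. By \eqref{eq:symbol},
\[
|\nabla^j\hat q_n|\lesssim\delta_n|a|^{-2-j}+r_n^{-1}|a|^{-3-j},\qquad j=0,1,2.
\]
Hence $V[(1-\chi)\hat q_n]$ and its gradient tend to zero on the closed unit hemisphere. The measures $\chi\hat q_n\,da$ are nonnegative, have bounded mass, and concentrate at the origin. Along a subsequence they converge to a point mass $m$, and Fatou's lemma in the original variable gives $m\geq\int\jb{a}^{-3}da>0$. Thus $V[\hat q_n]\to\frac m{2\pi}x/|x|^3$ on the hemisphere, together with the gradients. This contradicts the failure of \eqref{eq:convex} at $x_n/r_n$. So $h_*f$ is convex for small $\delta$.

In the radial case Step 1 is not needed, and Step 2 preserves the symmetry.
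\end{proof}

\subsection{Potential Fields}

The potential field of a bipolar flux is
\[
B_0=-\nabla\psi,\qquad\psi(x)=\frac1{2\pi}\int_{\R^2}\frac{f(a)}{|x-a|}\,da.
\]
It is smooth on $\Ob$, and $|B_0|\lesssim\jb{x}^{-3}$ because $f$ has integral zero.

\begin{proposition}\label{prop:potential}
If the potential field has no zeros on $\supp f$, it satisfies \eqref{eq:B0}.
\end{proposition}

\begin{proof}
The field $A(x)=e_3\times\int_0^\infty B_0(x+te_3)\,dt$ is a vector potential of $B_0$, and $|A|\lesssim\jb{x}^{-2}$. It is therefore enough to bound $\int_\gamma\jb{x}^{-2}|dx|$ uniformly over the anchored lines $\gamma$.

We use the inequality of \L ojasiewicz \cite{Loj}: if $F$ is real analytic near $x_0$, then $|F-F(x_0)|^\beta\lesssim|\nabla F|$ near $x_0$, for some $\beta\in(0,1)$. Suppose that $F$ is $C^1$ on a compact set $K$ and analytic near each of its critical points in $K$. A finite covering gives $\beta<1$ and numbers $c_1,\dots,c_l$ with
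\[
|\nabla F|^{-1}\lesssim1+\sum_j|F-c_j|^{-\beta}\qquad\text{on }K.
\]
On a gradient line $F$ is monotone and the length element is $|dF|/|\nabla F|$. Hence the parts of the gradient lines which lie in $K$ have uniformly bounded length.

Choose $R$ with $\supp f\subset\{|a|<R/2\}$. Since $\psi$ is analytic on $\R^3\setminus\supp f$, the above applies to $F=\psi$ on $\Ob\cap\{|x|\leq R\}$. For $|x|\geq R$ we use the variable $y=x/|x|^2$, for which $|dy|=|x|^{-2}|dx|$. The formula
\[
|x-a|^{-1}=|y|\big(1-2a\cdot y+|a|^2|y|^2\big)^{-1/2}
\]
shows that $F=\psi^2$ is an analytic function of $y$ for $|y|\leq1/R$. The inversion is conformal and $\psi$ is strictly monotone on $\gamma$. So, apart from at most one point, the image of $\gamma$ consists of at most two gradient lines of $F$. This bounds the rest of the integral.
\end{proof}

We finish with the two examples announced after Theorem \ref{thm:main}.

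\emph{Two round spots.} Let $q\geq0$ be smooth, radial, and positive exactly in the open unit disc. Let $f(a)=q(a)-q(a-Le_1)$ with $L$ large, and put $V^0=V[q]$. Then
\[
B_0(x)=V^0(x)-V^0(x-Le_1),\qquad V(x)=V^0(x)+V^0(x-Le_1).
\]
We have $V^0_3>0$ in $\Omega$ and on the open unit disc, and $x\cdot V^0>0$ on the rest of $\partial\Omega$. Hence $|V^0|\simeq\jb{x}^{-2}$. For a small fixed $c>0$, neither $B_0$ nor $V$ vanishes within distance $cL$ of the two centres. Elsewhere put $x=Ly$. Up to a constant factor, $L^2B_0$ and $L^2V$ equal
\[
\frac y{|y|^3}\mp\frac{y-e_1}{|y-e_1|^3}+O\big(L^{-1}\jb{y}^{-3}\big),
\]
and the error estimate can be differentiated in $y$. With the upper sign the main term has modulus $\gtrsim\jb{y}^{-3}$. With the lower sign it is comparable to $|y|^{-2}$ at infinity and vanishes only at $e_1/2$, where its derivative $16(I-3e_1\otimes e_1)$ is invertible. So for large $L$ the potential field has no zeros in $\Ob$, and $f$ is nondegenerate. By Proposition \ref{prop:potential}, parts (i) and (iii) of Theorem \ref{thm:main} apply.

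\emph{A spot inside a ring.} By Proposition \ref{prop:convex} there are radial convex fluxes consisting of a positive central spot and a negative ring. Each line of the potential field, together with its closing segment, lies in a plane through the axis. The field is tangent to this plane, so $\cA_{B_0}=0$ and part (ii) applies. Here $\tau^N$ is the result of rotating the central spot rigidly through the angle $2\pi N$, which leaves the boundary flux unchanged at all times. For $|N|\geq N_0$ the twisted field has no equilibrium in its class, axisymmetric or not.

\appendix
\section{Appendix}

The following lemma justifies the integration along field lines. We use the notation of Definition \ref{def:lines}.

\begin{lemma}\label{lem:lines}
Let $B\in C^1(\Ob;\R^3)$ be divergence free, and suppose that $f=B_3|_{\partial\Omega}$ has compact support. Put $\Sigma'=(\Sigma_+\setminus\Sigma)\cup(\Sigma_-\setminus b(\Sigma))$.

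(i) The set $\Sigma$ is open, and $b$ is a $C^1$ bijection from $\Sigma$ onto an open subset of $\Sigma_-$ which preserves the measure $|f|\,da$.

(ii) The curves $\gamma_a$, $a\in\Sigma\cup\Sigma'$, are disjoint. If $S\subset\Sigma\cup\Sigma'$ is a Borel set, $\Omega(S)$ is the union of the corresponding curves, and $k\geq0$ is a Borel function, then
\[
\int_{\Omega(S)}k\,dx=\int_S\int_0^{T(a)}k(\gamma_a(t))\,dt\,|f(a)|\,da.
\]

(iii) For almost every $a\in\Sigma'$ the curve $\gamma_a$ is unbounded.
\end{lemma}

\begin{proof}
Extend $B$ to a $C^1$ field on $\R^3$, with local flow $\phi_t$. An anchored line is transversal to $\partial\Omega$ at both ends. Part (i) therefore follows from the implicit function theorem, applied in both time directions, and from the invariance of the flux form under the flow in $\Ob$.

The map $(a,t)\mapsto\phi_t(a)$, $a\in\partial\Omega$, has Jacobian $f(a)\det D\phi_t(a)$. By Liouville's formula $\det D\phi_t=1$ for as long as the trajectory stays in $\Ob$. By uniqueness of integral curves, two lines starting at different points of the same polarity do not meet in $\Omega$. If lines starting at $a\in\Sigma_+$ and $a'\in\Sigma_-$ meet, then $a\in\Sigma$ and $a'=b(a)$. Part (ii) is now the change of variables formula on the open sets $\{a\in\Sigma_\pm,\ 0<t<T(a)\}$.

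For (iii), apply (ii) with $k$ the indicator function of a ball. It shows that the bounded lines with $T(a)=\infty$ start in a null set. A bounded line with $T(a)<\infty$ ends at a point $c\in\partial\Omega$, and if $a\in\Sigma'$, then $f(c)=0$. All points of such a line are critical values of the $C^1$ map $(c,t)\mapsto\phi_t(c)$. By Sard's theorem they form a null set in $\R^3$, and by (ii) the corresponding footpoints form a null set in $\R^2$.
\end{proof}

\end{document}
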